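\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\h}{\operatorname{h}}
\newcommand{\hF}{\operatorname{h}_{\mathcal{F}}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}

\title{A polynomial-time isogeny test for Jacobians of curves over number fields}
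\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given two curves over a number field $K$, we show that one can decide in deterministic polynomial time whether their Jacobians are isogenous over $K$. The genus and the field are part of the input, and no conjecture is assumed. In particular, one can decide in polynomial time whether two curves over $\Q$ have the same number of points modulo almost every prime. The proof rests on a lower bound for the distance from a period of an abelian variety to a suitable subspace of its tangent space. The logarithm of this bound is polynomial in the dimension, whereas the explicit estimates of Gaudron and of Gaudron--R\'emond depend on the dimension at least exponentially.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a number field of degree $d$, and let $A$ be an abelian variety of dimension $g$ over $K$. For a prime $p$, the Galois action on the $p$-power torsion of $A$ gives a representation
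\[
\rho_{A,p^\infty}:\operatorname{Gal}(\overline K/K)\to\operatorname{GL}_{2g}(\Q_p).
\]
Faltings \cite{faltings} proved in 1983 that this representation determines $A$ up to $K$-isogeny. The cost of comparing two such representations is therefore the cost of testing for an isogeny. For Jacobians, which have a short description by equations, this leads to the following question.

\begin{question}\label{q:main}
Can one decide whether the Jacobians of two curves over $K$ are $K$-isogenous in time polynomial in the length of the equations of the curves and of $K$?
\end{question}

The isogeny estimates of Masser and W\"ustholz \cite{mw} reduce the decision to a finite search. They were made explicit in \cite[Th\'eor\`eme 1.4]{gr-pol}, in terms of the stable Faltings height $\hF$, and later sharpened in \cite{gr-new}.

\begin{theorem}[Gaudron--R\'emond]\label{thm:gr}
If $B$ is $K$-isogenous to $A$, there is a $K$-isogeny $A\to B$ of degree at most
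\[
\left((14g)^{64g^2}\,d\,\max\{1,\hF(A),\log d\}^2\right)^{1024g^3}.
\]
\end{theorem}

A search up to such a bound takes time at least exponential in $g$. A better estimate cannot avoid this, since for a non-CM elliptic curve $E$ and a $2$-isogenous curve $E'$ every isogeny $E^g\to E'^g$ has degree at least $2^g$.

In this article we answer Question \ref{q:main} affirmatively. The field is given as $K=\Q[T]/(F)$, with $F\in\Z[T]$ monic and irreducible. A curve is given by an absolutely irreducible polynomial in $K[x,y]$, and its Jacobian is that of the smooth projective model. Polynomials are written densely, with integers in binary.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given a number field $K$ and curves $C_1,\dots,C_m,C'_1,\dots,C'_{m'}$ over $K$, decides whether
\[
\operatorname{Jac}C_1\times\dots\times\operatorname{Jac}C_m
\qquad\text{and}\qquad
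\operatorname{Jac}C'_1\times\dots\times\operatorname{Jac}C'_{m'}
\]
are isogenous over $K$. On an input of length $\ell\ge2$ it uses at most $\ell^c$ bit operations, where $c$ is an absolute constant.
\end{theorem}

Faltings's theorem and the Chebotarev density theorem give the following reformulation.

\begin{corollary}
One can decide in deterministic polynomial time whether two curves $C,C'$ over $\Q$, of arbitrary genus, have smooth projective models with the same number of points over $\mathbb F_p$ for all but finitely many $p$.
\end{corollary}

The algorithm never constructs an isogeny. It looks for an approximate relation between the two period matrices, and we prove that polynomially many correct digits already force an isogeny to exist. Fix an embedding $K\subset\C$, and write $t_A$ for the tangent space of $A$ and $\Omega_A\subset t_A\otimes\C$ for its period lattice. The norm and the height $\h(M)$ below are defined in Section \ref{sec:prelim}.

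\begin{theorem}\label{thm:approx}
There is an effective absolute constant $c$ with the following property. Let $A,B$ be principally polarised abelian varieties of dimension $g$ over $K$. Let $M:t_A\to t_B$ be $K$-linear, and let $R:\Omega_A\to\Omega_B$ be an injective homomorphism, extended $\R$-linearly. Set $Z=\max\{2,g,d,\hF(A),\hF(B),\h(M)\}$. If
\[
\|M-R\|\le\exp(-Z^c),
\]
then $A$ and $B$ are isogenous over $K$.
\end{theorem}

The proof of Theorem \ref{thm:main} has three steps.
\begin{itemize}
\item We bound from below the distance from a period to a subspace $W$ of the tangent space, provided that $W$ meets the tangent space of every abelian subvariety in at most half its dimension (Theorem \ref{thm:distance}). We use Bost's slope method \cite{bost-bourbaki} and the classical extrapolation along a period, as in \cite{pw,gr-per}. In place of a zero estimate we use an interpolation estimate (Proposition \ref{prop:interpolation}). This change makes the dependence on the dimension polynomial.
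\item If $\Hom_K(A,B)=0$, a pair $(M,R)$ with $M-R$ very small contradicts this bound on $A^{2g}\times B^{2g}$. We reduce Theorem \ref{thm:approx} to this case by cancelling the common factors of $A$ and $B$. This is done in Section \ref{sec:approx}.
\item Lattice reduction produces a space of approximate relations between the period matrices. No deterministic polynomial-time method is known for deciding whether a general space of matrices contains an invertible element. However, $A$ and $B$ are isogenous as soon as $A^k$ and $B^k$ are, so it is enough to compute a non-commutative rank. This can be done in polynomial time \cite{ggow,iqs}. The details are in Section \ref{sec:test}.
\end{itemize}

\subsection{Other approaches to the isogeny problem}

One can compare traces of Frobenius at finitely many primes, following Faltings and Serre. Small bounds for these primes require Riemann hypotheses, already for elliptic curves \cite{serre}. In practice, homomorphisms between Jacobians are guessed from numerical periods and then certified by constructing a correspondence \cite{vanwamelen,cmsv}. Our use of lattice reduction comes from that method, and Theorem \ref{thm:approx} replaces the certification.

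Lower bounds for linear forms in periods were proved in general by Philippon and Waldschmidt \cite{pw}, and explicitly for abelian varieties by Gaudron \cite{gaudron}. They apply more widely than Theorem \ref{thm:distance}, but the number of digits that they require is at least exponential in the dimension. We know of no earlier unconditional isogeny test whose running time is subexponential in the genus.

\paragraph{Unsolved cases}
Theorem \ref{thm:approx} does not assert that $M$ itself is tangent to an isogeny, and our algorithm does not compute $\Hom_K(A,B)$. It also does not decide isogeny over $\overline K$, since the field of definition of the homomorphisms can have degree exponential in $g$. The exponents are large, and we have not tried to optimise them.

\section{Preliminaries}\label{sec:prelim}

This section fixes our conventions on heights and records the results on abelian varieties that we need. Throughout, $K\subset\C$ is a number field of degree $d$, and every $O(1)$ is an effective absolute constant.

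\subsection{Heights of linear maps}

We consider $K$-vector spaces $U$ which, over some finite extension $K'$ of $K$, carry the structure of a Hermitian vector bundle over $\cO_{K'}$. This gives a norm at every place $v$ of $K'$. Absolute values extend the usual ones on $\Q$, and we use the weights $n_v=[K'_v:\Q_v]/[K':\Q]$. We write $\adeg U$ for the Arakelov degree divided by $[K':\Q]$. The space $K^r$ has its standard norms. The height of a linear map is
\[
\h(M)=\sum_v n_v\log^+\|M\|_v .
\]
These quantities do not change when $K'$ is enlarged. A norm without a subscript refers to the fixed embedding $K\subset\C$. The places above this embedding have total weight at least $1/d$, so $\log\|M\|\le d\h(M)$ when $M$ is defined over $K$.

\begin{lemma}\label{lem:inverse}
If $M:U\to V$ is an isomorphism of spaces of dimension $r$, then
\[
0\le \h(M^{-1})\le r\h(M)+\adeg V-\adeg U .
\]
\end{lemma}

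\begin{proof}
Using singular values at the infinite places and elementary divisors at the finite ones, we have $\log^+\|M^{-1}\|_v\le r\log^+\|M\|_v-\log\|\det M\|_v$. Sum over $v$, and use $\sum_vn_v\log\|\det M\|_v=\adeg U-\adeg V$.
\end{proof}

\subsection{Principally polarised abelian varieties}

Let $A$ be a principally polarised abelian variety of dimension $g$ over $K$, and choose $K'$ over which it is semistable. We give $t_A$ the lattice defined by the N\'eron model over $\cO_{K'}$ and the Hermitian norms defined by the polarisation. Products carry the product polarisation. Each period lattice has covolume $1$. With Deligne's normalisation of the Faltings height, it follows that
\begin{equation}\label{eq:degree}
\adeg t_A=\tfrac g2\log\pi-\hF(A).
\end{equation}
For a homomorphism $\varphi$ of principally polarised abelian varieties, set $|\varphi|=\operatorname{Tr}(\varphi^\dagger\varphi)^{1/2}$. Here $\dagger$ is the Rosati adjoint and the trace is taken on homology. The tangent map of $\varphi$ has norm at most $1$ at the finite places and at most $|\varphi|$ at the infinite ones.

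\begin{theorem}\label{thm:cited}
Let $A$ be as above.
\begin{enumerate}
\item We have $\hF(A)\ge-g$.
\item If $\rho_\sigma$ is the least norm of a non-zero period at $\sigma:K\to\C$, then
\[
\frac1d\sum_\sigma\rho_\sigma^{-2}\le14\max\{1,\hF(A),\log g!\}.
\]
\item The covolume of $\End_K(A)$ for $|\cdot|$ is at most $\exp\left(\max\{2,g,d,\hF(A)\}^{O(1)}\right)$.
\item Let $\cL$ be a symmetric ample line bundle on $A_{\overline K}$, rigidified at the origin. For suitable $K'$, it extends to a cubical line bundle on an open subgroup scheme $\mathcal A$ of the N\'eron model with the following property. Endowed with the $L^2$-norms for the cubical metrics and the Haar probability measures, $H^0(\mathcal A,\cL)$ is semistable of normalised slope
\[
-\tfrac12\hF(A)+\tfrac14\log\left((2\pi)^{-g}h^0(A,\cL)\right).
\]
In particular, each of its quotients $Q$ satisfies $\adeg Q\ge-(\tfrac12\hF(A)+g)\dim Q$.
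\end{enumerate}
\end{theorem}

Part 1 is due to Bost and is proved in the appendix of \cite{gr-per}. Part 2 is the matrix lemma of Masser and Autissier, in the form of \cite[Th\'eor\`eme 1.1]{gr-per}. Part 3 is a weak form of the explicit discriminant estimates of Gaudron and R\'emond \cite[Th\'eor\`eme 1.9]{gr-new}; see also \cite{gr-pol}. Part 4 is due to Bost and builds on work of Moret-Bailly; see \cite[\S4]{bost-bourbaki} and \cite[Theorem 4.10]{bost-duke}.

\begin{lemma}\label{lem:periods}
Let $Z\ge\max\{1000,g,d,\hF(A)\}$. At every infinite place, each non-zero period of $A$ has norm at least $2Z^{-2}$, and there are $2g$ periods of norm at most $Z^3$ which are independent over $\R$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:cited}(2) gives $\rho_\sigma^{-2}\le14Z^3\le Z^4/4$. Since the polarisation is principal, the Euclidean dual of a period lattice $\Omega$ is $i\Omega$. By Banaszczyk's transference theorem \cite{banaszczyk}, the last minimum of $\Omega$ is then at most $2g/\rho_\sigma\le Z^3$.
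\end{proof}

\begin{lemma}\label{lem:smallisogeny}
Let $A,B$ be $K$-isogenous principally polarised abelian varieties of dimension $g$, and let $Z\ge\max\{2,g,d,\hF(A)\}$. Then $\hF(B)\le Z^{O(1)}$, and there are $K$-isogenies $\varphi$ in both directions with $\log|\varphi|\le Z^{O(1)}$.
\end{lemma}

\begin{proof}
An isogeny of degree $\delta$ changes $\hF$ by at most $\frac12\log\delta$, so Theorem \ref{thm:gr} gives the first claim. The lattice $\End_K(A\times B)$ has rank at most $16g^2$, and its non-zero elements have norm at least $1$. By Theorem \ref{thm:cited}(3) and Minkowski's second theorem, its $\Q$-span has a basis of endomorphisms of norm at most $\exp(Z^{O(1)})$. Taking components, we find homomorphisms $\varphi_j$ with the same bound which span $\Hom_K(A,B)\otimes\Q$.

The degree of $\sum a_j\varphi_j$ is a non-zero polynomial of degree $2g$ in the $a_j$. It is therefore non-zero for some integers $0\le a_j\le2g$. The other direction is identical.
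\end{proof}

\section{Interpolation along a subspace}

In this section we work over $\C$, and we show that a small power of an ample line bundle realises all jets of high order along a subspace. Interpolation estimates on group varieties go back to Masser \cite{masser}, and they were related to Seshadri constants by Fischler and Nakamaye \cite{fn}. Lemma \ref{lem:curves} is a weighted form of Nakamaye's differentiation argument \cite{nakamaye}.

Let $X$ be a complex abelian variety of dimension $n$, with an ample line bundle $\cL$. Let $W\subset t_X$ be a subspace such that
\begin{equation}\label{eq:half}
2\dim(W\cap t_Y)\le\dim Y
\end{equation}
for every abelian subvariety $Y\subseteq X$. Fix an integer $q\ge1$. Let $\fa\subset\cO_X$ be the ideal, cosupported at $0$, of the functions $f$ such that $f\circ\exp|_W$ vanishes to order at least $q$ at $0$. In exponential coordinates, it is generated by the monomials of degree $q$ and the linear forms vanishing on $W$.

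\begin{proposition}\label{prop:interpolation}
For every integer $D>n^2\sqrt q$, the map $H^0(X,\cL^D)\to\cL^D\otimes\cO_X/\fa$ is surjective.
\end{proposition}

We first bound the contact of a curve with $\fa$. For an irreducible curve $C\subset X$, set $m(C)=\sum_b\ord_b\fa$, where $b$ runs over the branches of $C$ at $0$.

\begin{lemma}\label{lem:curves}
We have $m(C)\le n\sqrt q\,(\cL\cdot C)$.
\end{lemma}

\begin{proof}
We may assume that $0\in C$. The sums $C+\dots+C$ grow strictly in dimension until they form an abelian subvariety $Y$. Hence, with $r=\dim Y$, every point of $Y$ is a sum of $r$ points of $C$.

Choose linear coordinates $z_1,\dots,z_r$ on $t_Y$ in which $W\cap t_Y$ is given by $z_{a+1}=\dots=z_r=0$. By \eqref{eq:half} we have $a\le r/2$. Give $z_i$ weight $1/q$ if $i\le a$ and weight $1$ otherwise. For $i>a$, the form $z_i$ extends to a linear form on $t_X$ vanishing on $W$. It follows that a monomial of weight $\mu$ has order at least $\mu\ord_b\fa$ along each branch $b$.

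Let $\partial_1,\dots,\partial_r$ be the invariant derivations dual to the $z_i$. For a non-zero $s\in H^0(Y,\cL^N)$ and $y\in Y$, let $\ind_y(s)$ be the least weight of a multi-index $\alpha$ with $\partial^\alpha s(y)\ne0$. By the Leibniz rule, it does not depend on the local trivialisation used to differentiate. We claim that
\begin{equation}\label{eq:index}
\ind_{y+x}(s)\ge\ind_y(s)-\frac{N(\cL\cdot C)}{m(C)}\qquad(y\in Y,\ x\in C).
\end{equation}
Indeed, let $\mu$ be the minimum of the index on $y+C$. Choose $\alpha$ of weight $\mu$ such that $\partial^\alpha s$ does not vanish identically on $y+C$. All derivatives of smaller weight vanish on this curve, so $\partial^\alpha s$ defines a non-zero global section of $\cL^N|_{y+C}$. Its Taylor expansion at $y$ involves only monomials of weight at least $\ind_y(s)-\mu$. Counting zeros on the normalisation gives $(\ind_y(s)-\mu)\,m(C)\le N(\cL\cdot C)$, which proves \eqref{eq:index}.

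Now fix $0<\tau<q^{-1/2}$. As $N\to\infty$, the number of multi-indices of weight less than $\tau N$ is $(1+o(1))q^a(\tau N)^r/r!$. For large $N$ this is less than $N^r\le h^0(Y,\cL^N)$, so there is $s\ne0$ with $\ind_0(s)\ge\tau N$. Applying \eqref{eq:index} $r$ times to reach a point where $s$ does not vanish, we get $\tau\le r(\cL\cdot C)/m(C)$. Let $\tau$ tend to $q^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:interpolation}]
Let $\pi:X'\to X$ be a log resolution of $\fa$ which is an isomorphism away from $0$, and write $\fa\cO_{X'}=\cO_{X'}(-E)$. The divisor $-E$ has non-negative degree on the curves contracted by $\pi$. The degree of $E$ on the strict transform of a curve $C$ is $m(C)$. By Lemma \ref{lem:curves}, the class $n\sqrt q\,\pi^*\cL-E$ is therefore nef, and so $D\pi^*\cL-nE$ is nef and big.

The Kawamata--Viehweg theorem gives $H^1(X',K_{X'}+D\pi^*\cL-nE)=0$. Since $K_X$ is trivial, the Leray spectral sequence yields $H^1(X,\cL^D\otimes\mathcal J)=0$, where $\mathcal J=\pi_*\cO_{X'}(K_{X'/X}-nE)$ is the multiplier ideal of $\fa^n$. Hence $H^0(X,\cL^D)$ surjects onto $\cL^D\otimes\cO_X/\mathcal J$, which is supported at $0$. Finally, $\mathcal J\subseteq\fa$ by Skoda's theorem \cite[Theorem 9.6.21]{lazarsfeld}.
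\end{proof}

\section{Distance from a period to a subspace}

We now combine Proposition \ref{prop:interpolation} with the product formula. A subspace of $t_X$ always carries the induced norms.

\begin{theorem}\label{thm:distance}
Let $X$ be a principally polarised abelian variety of dimension $n$ over $K$. Let $W\subset t_X$ be a $K$-subspace satisfying \eqref{eq:half} for every abelian subvariety $Y\subseteq X$ defined over $K$, and let $u\in\Omega_X$ be non-zero. For every integer
\[
Z\ge\max\{1000,\ n,\ d,\ \hF(X),\ -\adeg W,\ \|u\|\}
\]
we have $\dist(u,W\otimes\C)>\exp(-Z^{25})$.
\end{theorem}

The hypothesis extends to all abelian subvarieties over $\overline K$, and hence over $\C$. Indeed, the function $\phi(Y)=2\dim(W\cap t_Y)-\dim Y$ satisfies
\[
\phi(Y+Y')+\phi((Y\cap Y')^0)\ge\phi(Y)+\phi(Y').
\]
Thus there is a largest $Y$ at which $\phi$ attains its maximum. It is Galois stable, so the maximum is at most $0$.

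Suppose that the conclusion fails. By Lemma \ref{lem:periods} we have $\|u\|\ge2Z^{-2}$, so $w=\dim W$ is positive. Moreover $w\le n/2\le Z/2$. We will attach a determinant to $W$ and estimate it in two ways. Set
\[
D=Z^{13},\qquad k=Z^{21},\qquad T=Z^{20},\qquad S=Z^4,
\]
and let $I=\{\alpha\in\N^w:|\alpha|\le k\}$, a set of cardinality $N=\binom{k+w}{w}$.

\subsection{The determinant}

Let $\cL$ be a rigidified symmetric line bundle representing the polarisation. Apply Theorem \ref{thm:cited}(4) to $\cL^D$, and work over the resulting field $K'$. Let $Q$ be the quotient of $H^0(X,\cL^D)$ by the sections vanishing to order at least $k+1$ along $W$ at $0$. Since $D>n^2\sqrt{k+1}$, Proposition \ref{prop:interpolation} shows that $\dim Q=N$.

Let $e_1,\dots,e_w$ be a basis of $W$, with invariant derivations $\partial_1,\dots,\partial_w$. Let $\tau$ be a local generator of $\cL^D$ with $\tau(0)=1$, and set $m=\sum_{\alpha\in I}\alpha_1\le kN$. We obtain an isomorphism
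\begin{align*}
\delta:\det Q&\longrightarrow(\det W^\vee)^{\otimes m},\\
s_1\wedge\dots\wedge s_N&\longmapsto\det\big(\partial^\alpha(s_i/\tau)(0)\big)_{\alpha,i}\cdot(e_1^*\wedge\dots\wedge e_w^*)^{\otimes m}.
\end{align*}
A change of $\tau$ multiplies the matrix by a unipotent one. A change of basis $G$ of $W$ multiplies its determinant by $(\det G)^m$. Hence $\delta$ does not depend on these choices, and we may make them separately at each place. The product formula and Theorem \ref{thm:cited}(4) give
\begin{equation}\label{eq:lower}
\sum_vn_v\log\|\delta\|_v=\adeg Q+m\,\adeg W\ge-\tfrac32NZ-kNZ\ge-2NZ^{22}.
\end{equation}

\subsection{Local estimates}

\begin{lemma}\label{lem:allplaces}
We have $\|\delta\|_v\le1$ if $v$ is finite, and $\log\|\delta\|_v\le NZ^{22}$ if $v$ is infinite.
\end{lemma}

\begin{proof}
At a finite place, take an integral basis of $W$, integral sections lifting an integral basis of $Q$, and a generator $\tau$ on the model. Invariant derivations of the model preserve its local rings, so all entries of the matrix are integral.

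At an infinite place, represent a section $s$ of $L^2$-norm $1$ by its theta function $\vartheta$, so that
\[
\|s(\exp z)\|=|\vartheta(z)|\exp(-\tfrac\pi2D\|z\|^2).
\]
By Lemma \ref{lem:periods}, an open ball of radius $Z^{-2}$ embeds in the torus, which has volume $1$. The volume of the ball is at least $Z^{-5n}$. The mean value inequality for the holomorphic function $z\mapsto\vartheta(z_0+z)\exp(-\pi D\langle z,z_0\rangle)$ therefore gives
\[
\|s(\exp z_0)\|^2\le Z^{5n}\exp(\pi DZ^{-4})\le e^{2D}.
\]
Thus $|\vartheta(z)|\le\exp(D+2D\|z\|^2)$. For unit vectors $a_1,\dots,a_j$ with $j\le k$, Cauchy's inequality with radii $1/k$ now gives
\begin{equation}\label{eq:cauchy}
|\partial_{a_1}\cdots\partial_{a_j}\vartheta(z)|\le k^k\exp\big(D+2D(\|z\|+1)^2\big).
\end{equation}

Identify $Q_v$ with the orthogonal complement of the kernel of the quotient map, and take $e_1,\dots,e_w$ orthonormal. Then $\|\delta\|_v=|\det\Phi|$, where
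\[
\Phi:Q_v\to\C^I,\qquad\vartheta\mapsto(\partial^\alpha\vartheta(0))_{\alpha\in I}.
\]
Since $N\le(k+1)^n$, inequality \eqref{eq:cauchy} gives $\|\Phi\|\le\sqrt N\,k^ke^{3D}\le k^{2k}\le\exp(Z^{22})$.
\end{proof}

\begin{lemma}\label{lem:gain}
If $v$ lies above the fixed embedding $K\subset\C$, then $\log\|\delta\|_v\le NZ^{22}-\frac12NZ^{24}$.
\end{lemma}

\begin{proof}
Choose the orthonormal basis so that $e_1$ is the unit vector in the direction of the orthogonal projection of $u$ to $W\otimes\C$. The vector $e'_1=u/\|u\|$ satisfies $\|e_1-e'_1\|\le Z^2\exp(-Z^{25})$. Define $\Phi'$ like $\Phi$, using the derivations along $e'_1,e_2,\dots,e_w$. For the rest of the proof, $\partial^\alpha$ refers to these derivations. Replacing one factor at a time and using \eqref{eq:cauchy}, we get
\begin{equation}\label{eq:perturb}
\|\Phi-\Phi'\|\le k\,\|e_1-e'_1\|\exp(Z^{22})\le\tfrac12\exp(-Z^{24}).
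\end{equation}

Let $V\subset Q_v$ be defined by the conditions $\partial^\alpha\vartheta(0)=0$ for all $\alpha\in I$ with $\alpha_1<T$. Their number is at most
\[
T\binom{k+w-1}{w-1}=\frac{Tw}{k+w}\,N\le\frac N2,
\]
so $\dim V\ge N/2$. Take $\vartheta\in V$ of norm $1$, and let $\alpha=(\alpha_1,\beta)\in I$ with $\alpha_1\ge T$. Then $\partial^\gamma\vartheta(0)=0$ whenever $\gamma\le(T-1,\beta)$ componentwise. Translation by a period multiplies $\vartheta$ by an invertible holomorphic function, so the same derivatives vanish at every point of $\Z u$. Hence the entire function
\[
f(\zeta)=(\partial^{(0,\beta)}\vartheta)(\zeta u)
\]
has zeros of order at least $T$ at $0,1,\dots,S-1$.

For $0\le j<S$, the factor $|\zeta-j|$ is at most $S$ when $|\zeta|\le1$ and at least $3S$ when $|\zeta|=4S$. The maximum principle and \eqref{eq:cauchy} give
\[
\max_{|\zeta|\le1}|f(\zeta)|\le3^{-TS}k^k\exp\big(D+2D(4SZ+1)^2\big)\le3^{-Z^{24}}\exp(50Z^{23}).
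\]
By Cauchy's inequality, $|\partial^\alpha\vartheta(0)|=\|u\|^{-\alpha_1}|f^{(\alpha_1)}(0)|$ is at most $(kZ^2)^k$ times this maximum. As $Z\ge1000$, it follows that
\[
\|\Phi'|_V\|\le3^{-Z^{24}}\exp(51Z^{23})\le\tfrac12\exp(-Z^{24}).
\]
With \eqref{eq:perturb} this gives $\|\Phi|_V\|\le\exp(-Z^{24})$. Complete an orthonormal basis of $V$ to one of $Q_v$, and apply Hadamard's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:distance}]
The infinite places have total weight $1$, and those of Lemma \ref{lem:gain} have total weight at least $1/Z$. The two lemmas give
\[
\sum_vn_v\log\|\delta\|_v\le NZ^{22}-\tfrac12NZ^{23},
\]
which contradicts \eqref{eq:lower}.
\end{proof}

\section{Approximate isogenies}\label{sec:approx}

This section proves Theorem \ref{thm:approx}. With its notation, we assume that $A$ and $B$ are not $K$-isogenous, and we must show that
\begin{equation}\label{eq:goal}
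\|M-R\|\ge\exp(-Z^{O(1)}).
\end{equation}
We may assume that $\|M-R\|\le1$, so that $\log\|R\|\le Z^{O(1)}$. Both period lattices have covolume $1$, so $|\det R|$ is a positive integer and
\begin{equation}\label{eq:Rinverse}
\|R^{-1}\|\le\|R\|^{2g-1}.
\end{equation}
If $M$ has a kernel, then $\|M-R\|\ge\|R^{-1}\|^{-1}$ and \eqref{eq:goal} holds. We therefore assume that $M$ is invertible.

\subsection{Varieties with no common factor}

\begin{proposition}\label{prop:coprime}
Inequality \eqref{eq:goal} holds if $\Hom_K(A,B)=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:periods}, choose independent periods $\omega_1,\dots,\omega_{2g}$ of $A$ and $\omega'_1,\dots,\omega'_{2g}$ of $B$, all of norm at most $Z^{O(1)}$. Write
\[
\omega'_i=\sum_jr_{ij}R\omega_j,\qquad(r_{ij})\in\operatorname{GL}_{2g}(\Q).
\]
By Cramer's rule, each $r_{ij}$ is a quotient of two determinants of $2g$ periods of $B$. These determinants are integers, of absolute value at most $\exp(Z^{O(1)})$ by Hadamard's inequality. Hence the $K$-isomorphism
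\[
G:t_A^{2g}\to t_B^{2g},\qquad(z_j)_j\mapsto\Big(\sum_jr_{ij}Mz_j\Big)_i
\]
has height at most $Z^{O(1)}$.

Set $X=A^{2g}\times B^{2g}$, and let $W\subset t_X$ be the graph of $G$. Lemma \ref{lem:inverse}, applied to $z\mapsto(z,Gz)$, and \eqref{eq:degree} give $-\adeg W\le Z^{O(1)}$. The period $u=(\omega_1,\dots,\omega_{2g},\omega'_1,\dots,\omega'_{2g})$ satisfies
\[
\|u\|\le Z^{O(1)},\qquad\dist(u,W\otimes\C)\le\exp(Z^{O(1)})\,\|M-R\|.
\]

It remains to check \eqref{eq:half}. An abelian subvariety $Y\subseteq X$ defined over $K$ is the image of a $K$-endomorphism of $X$. As $\Hom_K(A,B)=\Hom_K(B,A)=0$, it is a product $Y_A\times Y_B$ with $Y_A\subseteq A^{2g}$ and $Y_B\subseteq B^{2g}$. Both projections are injective on $W$, so
\[
\dim(W\cap t_Y)\le\min\{\dim Y_A,\dim Y_B\}\le\tfrac12\dim Y.
\]
Theorem \ref{thm:distance}, with a parameter of size $Z^{O(1)}$, now gives \eqref{eq:goal}.
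\end{proof}

\subsection{Cancelling the common factors}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
By Poincar\'e reducibility, $A$ and $B$ are $K$-isogenous to $A_0\times A_1$ and $A_0\times B_1$, where $\dim A_1=\dim B_1>0$ and $\Hom_K(A_1,B_1)=0$. By Zarhin's trick, the varieties
\[
P=(A_0\times A_0^\vee)^4,\qquad A'=(A_1\times A_1^\vee)^4,\qquad B'=(B_1\times B_1^\vee)^4
\]
have principal polarisations over $K$. By Lemma \ref{lem:smallisogeny} and Theorem \ref{thm:cited}(1), their Faltings heights have absolute value at most $Z^{O(1)}$. The same lemma gives isogenies
\[
\varphi:P\times A'\to A^8,\qquad\psi:B^8\to P\times B'
\]
with $\log|\varphi|,\log|\psi|\le Z^{O(1)}$. We use the same letter for a homomorphism and for its actions on tangent vectors and periods.

Let $\varepsilon:P\times A'\to P\times B'$ be the homomorphism $(x,a)\mapsto(x,0)$. For an integer $\lambda$, put
\[
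M_\lambda=\psi M^{\oplus8}\varphi+\lambda\varepsilon,\qquad R_\lambda=\psi R^{\oplus8}\varphi+\lambda\varepsilon .
\]
The determinants of $M_\lambda$ and $R_\lambda$ are polynomials in $\lambda$ which do not vanish at $0$. The determinants of their blocks from $P$ to $P$ are monic polynomials in $\lambda$. These four polynomials have at most $48g$ roots in total, so we can fix $0\le\lambda\le48g$ at which none of them vanishes.

Let $a=|\det R_\lambda|$, so that $aR_\lambda^{-1}$ maps periods to periods. Let $M'$ and $R'$ be the blocks of $aM_\lambda^{-1}$ and $aR_\lambda^{-1}$ from $B'$ to $A'$. By Jacobi's formula for complementary minors, both blocks are invertible. Lemma \ref{lem:inverse}, together with \eqref{eq:degree} and the argument for \eqref{eq:Rinverse}, bounds $\log a$, $\h(M_\lambda^{-1})$ and $\log\|R_\lambda^{-1}\|$ by $Z^{O(1)}$. The product decompositions are orthogonal at every place, so $\h(M')\le Z^{O(1)}$. Moreover, the identity
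\[
M_\lambda^{-1}-R_\lambda^{-1}=M_\lambda^{-1}\,\psi\,(R-M)^{\oplus8}\,\varphi\,R_\lambda^{-1}
\]
shows that $\|M'-R'\|\le\exp(Z^{O(1)})\|M-R\|$. Since $\Hom_K(B',A')=0$, Proposition \ref{prop:coprime} gives $\|M'-R'\|\ge\exp(-Z^{O(1)})$. This proves \eqref{eq:goal}.
\end{proof}

\section{The isogeny test}\label{sec:test}

We now prove Theorem \ref{thm:main}. Let $\ell$ be the length of the input, and write $K=\Q(\theta)$ for a fixed complex root $\theta$ of $F$. We use freely that arithmetic and linear algebra over $K$, and the approximation of complex roots, take polynomial time. We also use that an element of $K$ has Weil height $\ell^{O(1)}$ if and only if its coordinates in the basis $1,\theta,\dots,\theta^{d-1}$ have $\ell^{O(1)}$ bits.

\subsection{Differentials and periods}

Let $C$ be one of the input curves, of genus $g\ge1$, with Jacobian $J$. After a linear change of variables, its equation $f$ lies in $\Z[\theta][x,y]$, has total degree $e$, and is monic of degree $e$ in $y$. Let $\Delta(x)\ne0$ be its discriminant with respect to $y$.

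Every regular differential on $C$ has the form $P\,dx/f_y$ with $\deg P\le e-3$. Regularity imposes linear conditions on $P$, which involve $e^{O(1)}$ terms of the Puiseux expansions above $\infty$ and the roots of $\Delta$. These expansions can be computed in polynomial time \cite{chistov,walsh}. We thus obtain a basis $\eta_i=P_i\,dx/f_y$ of $H^0(C,\Omega^1)=t_J^\vee$ whose coefficients have $\ell^{O(1)}$ bits. Let $\iota=(\eta_1,\dots,\eta_g):t_J\to K^g$.

\begin{lemma}\label{lem:curveheights}
The numbers $\hF(J)$, $\h(\iota)$ and $\h(\iota^{-1})$ are at most $\ell^{O(1)}$.
\end{lemma}

\begin{proof}
We first show that the map $\eta\mapsto P$ has height at most $\ell^{O(1)}$, where polynomials are normed by their coefficients.

Let $v$ be finite. The lattice in $t_J^\vee$ consists of the sections of the relative dualising sheaf of a regular semistable model of $C$ over $\cO_{K'}$. It is unchanged by blowing up closed points, so we may use a regular model which dominates the projective plane model $\mathcal W$ defined by $f$. The trace map of duality sends this lattice into $H^0(\mathcal W,\omega_{\mathcal W})$. By adjunction, the latter consists of the forms $P\,dx/f_y$ with $P$ integral. Thus our map has norm at most $1$ at $v$.

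Let $v$ be infinite, and suppose that $\|\eta\|_v^2=\frac i2\int\eta\wedge\overline\eta\le1$. At least $e$ integers $x_0\in[1,4e^2]$ lie at distance greater than $1$ from the roots of $\Delta$. At each point $(x_0,y_j)$ above such an integer, the mean value inequality gives $|\eta/dx|\le1$. By Lagrange's formula,
\[
P(x_0,Y)=\sum_j\frac{\eta}{dx}(x_0,y_j)\,\frac{f(x_0,Y)}{Y-y_j},
\]
so $P(x_0,Y)$ has coefficients of absolute value at most $\exp(\ell^{O(1)})$. Interpolation in $x_0$ gives a bound of the same form for $P$.

The coordinates of $\eta$ in the basis $(\eta_i)$ are obtained from $P$ by a matrix of height $\ell^{O(1)}$. The resulting map $t_J^\vee\to K^g$ is the transpose of $\iota^{-1}$, so $\h(\iota^{-1})\le\ell^{O(1)}$. Lemma \ref{lem:inverse} and \eqref{eq:degree} give
\[
\h(\iota)+\hF(J)\le g\h(\iota^{-1})+\tfrac g2\log\pi.
\]
Since $\h(\iota)\ge0$ and $\hF(J)\ge-g$, both remaining bounds follow.
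\end{proof}

\begin{lemma}\label{lem:computeperiods}
There is an injective homomorphism $\gamma:\Z^{2g}\to\Omega_J$ with $\log\|\gamma\|\le\ell^{O(1)}$ such that, for every $\nu\ge1$, the matrix $\Pi=\iota\gamma$ can be computed to within $2^{-\nu}$ in time $(\ell+\nu)^{O(1)}$.
\end{lemma}

\begin{proof}
Let $\Sigma\subset\C$ be the set of roots of $\Delta$. For some $b=\ell^{O(1)}$, they have absolute value at most $2^b$ and mutual distances at least $2^{-b}$. Enclose each root in a rectangle of diameter less than $2^{-b}$, bounded by two horizontal and two vertical lines. As $\#\Sigma\le e^2$, we can choose these lines at distance at least $2^{-b}/(100e^2)$ from $\Sigma$, with rational coordinates of $\ell^{O(1)}$ bits.

Let $\Gamma$ be the graph formed by the bounded edges of the resulting grid. Each root lies alone in a bounded cell, so $\pi_1(\Gamma)$ surjects onto $\pi_1(\C\setminus\Sigma)$. Hence the inverse image $\widetilde\Gamma$ of $\Gamma$ in $C(\C)$ is a connected graph whose cycles generate $H_1(C(\C),\Z)$.

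Bisect the edges of $\Gamma$ until the length of each piece is at most a quarter of its distance from $\Sigma$. On a given edge only $O(e^2)$ pieces of each length need to be bisected, so there are $\ell^{O(1)}$ pieces in total. Let $x_0$ be an endpoint of a piece, and consider the disc about $x_0$ whose radius is twice the length of the piece. On this disc we have $|x|\le\exp(\ell^{O(1)})$ and $|\Delta(x)|\ge\exp(-\ell^{O(1)})$. The branches $y_j(x)$ and the integrands $P_i/f_y$ are therefore bounded there by $\exp(\ell^{O(1)})$, and distinct branches differ by at least $\exp(-\ell^{O(1)})$.

By Cauchy's inequality, $\nu+\ell^{O(1)}$ Taylor coefficients at $x_0$ suffice both to integrate along the piece and to match the branches at its other endpoint. These coefficients are computed exactly by Hensel lifting, modulo $f(x_0,Y)$. Their sizes are polynomial, since the $j$-th coefficient of a branch has denominator dividing $f_y(x_0,Y)^{2j-1}$, up to an integer of $j\ell^{O(1)}$ bits, and all its conjugates obey Cauchy's inequality. We then evaluate them at approximations of the roots of $f(x_0,Y)$.

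In this way we compute $\widetilde\Gamma$ and the periods of the fundamental cycles of a spanning tree. By Lemma \ref{lem:curveheights}, these periods have norm at most $\exp(\ell^{O(1)})$. By Lemmas \ref{lem:periods} and \ref{lem:curveheights} and Minkowski's theorem, the real Gram determinant of any subset of their images under $\iota$ is either $0$ or at least $\exp(-\ell^{O(1)})$. We can therefore select $2g$ independent periods greedily, and these define $\gamma$.
\end{proof}

Both lemmas extend to a product of Jacobians, by taking block diagonal maps. As in \eqref{eq:Rinverse}, the index of the image of $\gamma$ and the norm of $\gamma^{-1}$ are at most $\exp(\ell^{O(1)})$.

\subsection{Finding an invertible relation}

We call a list of square matrices $V_1,\dots,V_r$ over $\Q$ \emph{full} if, for some $k\ge1$, there are $k\times k$ matrices $T_j$ such that $\sum_jV_j\otimes T_j$ is invertible. This means that the list has full non-commutative rank. We use two results.

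\begin{theorem}\label{thm:ncrank}
Let $V_1,\dots,V_r$ be $n\times n$ matrices over $\Q$, with $n\ge2$.
\begin{enumerate}
\item \textup{(Garg--Gurvits--Oliveira--Wigderson \cite{ggow}, Ivanyos--Qiao--Subrahmanyam \cite{iqs}.)} One can decide in deterministic polynomial time whether the list is full.
\item \textup{(Derksen--Makam \cite{dm}.)} If it is full, suitable matrices $T_j$ exist for every $k\ge n-1$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A$ and $B$ be the two products of Jacobians. If their dimensions differ, we answer no, and if both are zero, we answer yes. Suppose that both have dimension $g\ge1$, and let $\iota_A,\gamma_A,\Pi_A$ and $\iota_B,\gamma_B,\Pi_B$ be as above. On the lattice
\[
\Lambda=M_g(\Z[\theta])\times M_{2g}(\Z)\cong\Z^{r},\qquad r=(d+4)g^2,
\]
consider the linear map $\Psi(U,V)=U\Pi_A-\Pi_BV$.

If $A$ and $B$ are $K$-isogenous, take an isogeny $\varphi$ as in Lemma \ref{lem:smallisogeny}. The matrices $\iota_B\varphi\iota_A^{-1}$ and $\gamma_B^{-1}\varphi\gamma_A$ have entries of height $\ell^{O(1)}$. Clearing their denominators, we find
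\begin{equation}\label{eq:relation}
x_0=(U_0,V_0)\in\Lambda\quad\text{with}\quad\Psi(x_0)=0,\quad\det V_0\ne0,\quad\|x_0\|\le2^H,
\end{equation}
where $H=\ell^{O(1)}$ is an integer known in advance.

The algorithm uses a precision $\nu$, which we fix at the end of the proof.
\begin{enumerate}
\item Regard $\Psi$ as a real matrix with $4g^2$ rows. Compute an integer matrix $\widetilde\Psi$ whose entries differ from those of $2^\nu\Psi$ by at most $1$.
\item Compute an LLL-reduced basis $b_1,\dots,b_r$ of the lattice $\{(x,\widetilde\Psi x):x\in\Lambda\}$. Keep the basis vectors of length at most $2r\cdot2^{H+r}$, and call their first components $(U_j,V_j)$.
\item Answer yes if and only if the list $(V_j)$ is full.
\end{enumerate}

Suppose that $A$ and $B$ are $K$-isogenous. By \eqref{eq:relation}, the vector $(x_0,\widetilde\Psi x_0)$ has length at most $2r\cdot2^H$. Let $b_p$ be the last basis vector occurring in it. Its length is at least that of the Gram--Schmidt vector $b_p^*$, and $\|b_i\|\le2^{(p-1)/2}\|b_p^*\|$ for $i\le p$ by \cite[Proposition 1.6]{lll}. Thus $b_1,\dots,b_p$ are all kept. The invertible matrix $V_0$ is then a linear combination of the $V_j$, and the algorithm answers yes.

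Conversely, suppose that the algorithm answers yes. The vectors that we keep satisfy
\[
\|(U_j,V_j)\|\le\exp(\ell^{O(1)}),\qquad\|\Psi(U_j,V_j)\|\le2^{-\nu}\exp(\ell^{O(1)}),
\]
with constants independent of $\nu$. Let $a$ be the index of the image of $\gamma_A$, and set
\[
M_j=a\,\iota_B^{-1}U_j\iota_A,\qquad R_j=a\,\gamma_BV_j\gamma_A^{-1}.
\]
Then $R_j$ maps $\Omega_A$ to $\Omega_B$, and $M_j-R_j=a\,\iota_B^{-1}\Psi(U_j,V_j)\gamma_A^{-1}$.

Take $k=2g$. By Theorem \ref{thm:ncrank}(2), the determinant of $\sum V_j\otimes T_j$ is a non-zero polynomial of degree $4g^2$ in the entries of the $k\times k$ matrices $T_j$. It is therefore non-zero for some $T_j$ with integer entries in $[0,4g^2]$. The maps
\[
M=\sum_jM_j\otimes T_j:t_{A^k}\to t_{B^k},\qquad R=\sum_jR_j\otimes T_j:\Omega_{A^k}\to\Omega_{B^k}
\]
satisfy $\|M-R\|\le2^{-\nu}\exp(\ell^{O(1)})$, and $R$ is injective. By Lemma \ref{lem:curveheights}, the parameter $Z$ of Theorem \ref{thm:approx} for $A^k$, $B^k$ and $M$ is at most $\ell^{O(1)}$, independently of $\nu$.

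We now fix $\nu=\ell^{c'}$, with an absolute integer $c'$ large enough for that theorem to apply. It shows that $A^k$ and $B^k$ are $K$-isogenous. The decomposition into simple factors is unique up to isogeny, so $A$ and $B$ are $K$-isogenous too.

With this choice of $\nu$, the three steps take time $\ell^{O(1)}$, by Lemma \ref{lem:computeperiods}, \cite{lll} and Theorem \ref{thm:ncrank}(1) respectively.
\end{proof}

\end{document}
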